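# Solitary Waves on Deep Stratified Water

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider steady gravity waves on an infinitely deep ideal fluid with a free surface and no surface tension. The undisturbed density is any positive non-increasing function of height which is constant at great depth. We prove that, unless the density is constant throughout, the Euler equations have true solitary waves, with finite energy and no oscillatory tail, at a sequence of speeds decreasing to the speed of long internal waves. Three points stand out: (1) for two layers this disproves, at every density ratio, the nonexistence conjectured by Lombardi and Iooss; (2) stratification is necessary, since homogeneous deep water has no solitary waves; (3) the waves consist of one or two Benjamin–Ono solitons, and in the second case a short surface wave is trapped between them. The proof combines a Fourier multiplier form of the equations with a flow force identity and a topological argument.

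## 1. Introduction

In a frame moving with the wave, a two-dimensional gravity wave on a stratified ideal fluid solves

$$
\varrho\,(\mathbf u\cdot\nabla)\mathbf u=-\nabla P-g\varrho\,(0,1),\qquad \nabla\cdot\mathbf u=0,\qquad \mathbf u\cdot\nabla\varrho=0. \tag{1.1}
$$

We take the fluid to be infinitely deep and bounded above by a streamline on which $P=0$. A solitary wave is a non-trivial solution which tends to a uniform horizontal flow of speed $c$ at infinity.

Such a fluid supports two kinds of small waves. Long internal waves are described by the Benjamin–Ono equation [3, 9, 20], whose solitons suggest that solitary waves exist. Surface waves of wavenumber $k$ travel at speed $\sqrt{g/|k|}$, so that *every* speed $c$ is in resonance with one of them. This suggests that a localized disturbance must radiate, and that solitary waves do not exist. The rigorous results fall into three groups.

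**1. The homogeneous fluid.** For constant density and irrotational flow there are no solitary waves. This was proved under a decay assumption by Hur [13], and without one by Ifrim and Tataru [14].

**2. The rigid lid.** If the free surface is replaced by a wall, the resonance disappears. For two layers, Amick [1] and Sun [21] showed that the Benjamin–Ono soliton then persists as an exact solution.

**3. Waves with ripples.** For two layers and a free surface, Iooss, Lombardi and Sun [15] constructed *generalized* solitary waves, in which a Benjamin–Ono core is accompanied by a periodic ripple extending to infinity. (See [22] for finite depth.) Lombardi and Iooss [18] proved that the ripple can be taken exponentially small in the amplitude of the core. They conjectured that true solitary waves do not exist in this regime.

The first two groups each omit one of the two kinds of wave, and the solutions in the third have infinite energy. To our knowledge, no true solitary wave of (1.1) on deep water at rest was known for any density profile.

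We show that such waves exist for *every* stable stratification which is constant at great depth but not constant throughout. Their speeds exceed the long-wave speed by an amount proportional to a small parameter $\varepsilon$. Either a single soliton persists without ripples for all small $\varepsilon$, or there is a sequence $\varepsilon\to0$ of solitary waves whose streamlines are displaced by

$$
\zeta(x,y)\approx\Big(\frac{2\varepsilon}{1+\varepsilon^2(x-\ell)^2}+\frac{2\varepsilon}{1+\varepsilon^2(x+\ell)^2}\Big)\varphi(y). \tag{1.2}
$$

Here $\varphi$ is the long internal mode, and $\ell$ grows faster than any power of $1/\varepsilon$. The ripple emitted by one hump is absorbed by the other. Between the humps it has amplitude of order $\ell^{-3/2}$.

The idea that two radiating humps can cancel each other's tails is not new. Mielke, Holmes and O'Reilly [19] proved a result of this type for reversible Hamiltonian systems in $\mathbb R^4$, by unfolding a given homoclinic orbit to a saddle-centre. Buryak [6] and Calvo and Akylas [7] developed the idea asymptotically for model wave equations; see also the review [8]. In finite depth, internal solitary waves without tails have been computed in [10, 11].

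Infinite depth raises separate difficulties. The essential spectrum of the spatial dynamical system passes through the origin [15], so the usual centre manifold reduction is not available. The humps interact algebraically through the deep fluid, and the phase shift of a ripple crossing a hump need not be small. Moreover, no lower bound for the ripple amplitude is known. We work with a fixed point equation for bounded Fourier multipliers, as in the long-wave constructions of Beale [2] and Friesecke and Pego [12], and we treat its resonant part as a Volterra equation. The interaction is computed from the flow force of Benjamin and Lighthill [4]. The argument needs no lower bound for the ripple.

## 2. Main result

We choose units in which the undisturbed density $\rho:(-\infty,0)\to(0,1]$ satisfies

$$
\rho\ \text{is non-increasing},\qquad \rho=1\ \text{on }(-\infty,-1),\qquad 0<\rho(0-)<1. \tag{2.1}
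$$

Jumps are allowed. Let $\mu$ be the probability measure on $[-1,0]$ with $\rho(y)=\mu((y,0])$ almost everywhere. It is not a point mass, and $\int v\,d\mu=\int_{-\infty}^0\rho v'\,dy$ for functions $v$ decaying at $-\infty$.

Write the streamline with undisturbed height $y$ as $Y=y+\zeta(x,y)$, and put $\lambda=g/c^2$. On this streamline the density is $\rho(y)$ and the velocity is $c(1,\zeta_x)/(1+\zeta_y)$. Bernoulli's law gives $P=g\int_y^0\rho+c^2\Pi$, where

$$
\Pi=\rho\Big(\frac12-\frac{1+\zeta_x^2}{2(1+\zeta_y)^2}-\lambda\zeta\Big).
$$

What remains of (1.1) is the vertical momentum equation, together with the surface condition:

$$
\partial_x\Big(\frac{\rho\,\zeta_x}{1+\zeta_y}\Big)+\partial_y\Pi+\lambda\rho\,\zeta_y=0\quad(y<0),\qquad \Pi=0\quad(y=0). \tag{2.2}
$$

By a *solitary wave* we mean a distributional solution $\zeta\ne0$ such that all $\partial_x^j\zeta$, $j\ge0$, are Lipschitz, $\sup|\nabla\zeta|<1$, and $\zeta,\nabla\zeta\to0$ at infinity. Equation (2.2) then makes $\Pi$ Lipschitz, so the pressure is continuous across density jumps. The flow is irrotational in each layer of constant density.

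Let $I=(-3,0)$. The speed of long internal waves is $\sqrt{g/\lambda_*}$, where

$$
\lambda_*=\min\Big\{\int_I\rho v'^2\,dy:\ v\in H^1(I),\ \int v\,d\mu=0,\ \int v^2d\mu=1\Big\}. \tag{2.3}
$$

By Lemma 3.1 below, the minimizers are multiples of a non-decreasing Lipschitz function $\varphi$, which equals a constant $\varphi_\infty<0$ for $y\le-1$. We normalize $\varphi$, and introduce $\varepsilon>0$, by

$$
\frac32\int_I\rho\,\varphi'^3dy=\varphi_\infty^2,\qquad \lambda=\lambda_*-\frac{\varepsilon\,\varphi_\infty^2}{\int\varphi^2d\mu}. \tag{2.4}
$$

The surface mode $\psi$ is the positive multiple of $e^{\lambda y}$ with $\int_{-\infty}^0\rho\psi^2dy=1$.

**Remark 2.1.** Formally, the long-wave ansatz $\zeta\approx q_0(x)\varphi(y)$ leads to the steady Benjamin–Ono equation $(\varepsilon+|D|)q_0=q_0^2$, where $D=-i\partial_x$. Its soliton is

$$
q_0(x)=\varepsilon Q(\varepsilon x),\qquad Q(X)=\frac2{1+X^2}.
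$$

The ansatz ignores the function $\psi(y)e^{i\lambda x}$, which solves the linearization of (2.2) for every $\lambda>0$.

**Theorem 2.2.** *Assume (2.1), and let $\lambda$ and $\varepsilon$ be related by (2.4).*

*(a) (existence and decay) For a sequence $\varepsilon\to0$, problem (2.2) has a solitary wave which is even in $x$ and satisfies*

$$
\frac{|\zeta|}{1+|y|}+|\nabla\zeta|\le\frac{C_\varepsilon}{1+x^2+y^2}. \tag{2.5}
$$

*In particular the wave has finite energy, and its surface elevation is $O(x^{-2})$.*

*(b) (asymptotic shape) At least one of the following holds, with errors uniform on $\mathbb R\times[-1,0]$.*

- *(i) Such a wave exists for every small $\varepsilon$, and $\zeta=q_0(x)(\varphi(y)+o(1))$.*
- *(ii) Such waves exist for a sequence $\varepsilon\to0$, and*
$$
\zeta=\big(q_0(x-\ell)+q_0(x+\ell)\big)\big(\varphi(y)+o(1)\big)+O\Big(\frac{\ell^{-3/2}}{1+x^2/\ell^2}\Big),
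$$
*where $\varepsilon^j\ell\to\infty$ for every $j$.*

*(c) (trapped ripple) In case (ii), uniformly for bounded $x$ and $-1\le y\le0$,*

$$
\ell^{3/2}\zeta(x,y)=\pm\sqrt{2\pi}\,\frac{\varphi_\infty}{\lambda}\,\psi(y)\cos\lambda x+o(1).
$$

For two layers with upper density $\rho_1\in(0,1)$ we have $\mu=(1-\rho_1)\delta_{-1}+\rho_1\delta_0$ and $1-\lambda(1-\rho_1)=\rho_1\varepsilon$. This is exactly the regime of [15, 18], so part (a) disproves the nonexistence of true solitary waves there. We expect (i) to fail but do not prove this. Thus the narrower question whether *single-humped* solitary waves exist remains open.

## 3. Fixed point form and the long-wave limit

From now on $\varepsilon$ is small, and $\nu=\varepsilon\log(1/\varepsilon)$. Constants $C$ do not depend on $\varepsilon$ or $\ell$.

We first confine the nonlinearity to a strip. Fix a smooth function $\chi(y)$ with $\chi=1$ for $y\ge-3/2$ and $\chi=0$ for $y\le-2$, and consider the action

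$$
\iint\mathcal L\,dy\,dx-\frac\lambda2\iint w^2d\mu\,dx,\qquad
\mathcal L=\rho\,\frac{(1+\chi'w)^2w_x^2+w_y^2}{2(1+\chi'w+\chi w_y)}. \tag{3.1}
$$

With $\chi\equiv1$ its Euler–Lagrange equation would be (2.2); compare [23]. For either choice of $\chi$, the first term is the weighted Dirichlet integral of the function $W$ defined by $W(x,y+\chi w)=w(x,y)$.

Let $w$ be a critical point of (3.1) with small Lipschitz norm and Lipschitz $x$-derivatives of all orders. Solving the Euler–Lagrange equation for $y$-derivatives shows that $w$ is smooth in $y<-1$. There the equation says that $\Delta W=0$, whichever $\chi$ is used. Hence the function $\zeta$ defined by $\zeta(x,y-(1-\chi)w)=w(x,y)$ solves (2.2), and $\zeta=w$ for $y\ge-3/2$. It therefore suffices to study (3.1).

Let $E=L^\infty(I)^3$, with norm $|\cdot|$ and bilinear pairing $\langle f,\xi\rangle=\int_If\cdot\xi\,dy$. Put $Jw=(w,w_x,w_y)|_{y\in I}$. For $\xi=(\xi_0,\xi_1,\xi_2)$ define

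$$
N(\xi)=-\nabla_\xi\Big(\mathcal L(y,\xi)-\tfrac12\rho(\xi_1^2+\xi_2^2)\Big)=N_2(\xi,\xi)+O(|\xi|^3),
$$

with $N_2$ symmetric and bilinear. The map $N$ is analytic near $0\in E$, and $N(\xi)$ vanishes for $y<-2$. The Euler–Lagrange equation of (3.1) is

$$
\iint\rho\nabla w\cdot\nabla v-\lambda\iint wv\,d\mu\,dx=\int\langle f,Jv\rangle\,dx\qquad\text{for all }v\in C_c^\infty(\mathbb R\times(-\infty,0]), \tag{3.2}
$$

with $f=N(Jw)$.

Below the strip, $w$ is the Poisson integral of its trace. After a Fourier transform in $x$, and dropping hats, (3.2) becomes

$$
B_{\lambda,|k|}(w,v)=\langle f,J_{-k}v\rangle\qquad\text{for all }v\in H^1(I), \tag{3.3}
$$

where $J_kv=(v,ikv,v')$ and

$$
B_{\lambda,s}(w,v)=\int_I\rho\,(w'v'+s^2wv)\,dy+s\,w(-3)v(-3)-\lambda\int wv\,d\mu.
$$

This form defines a Fredholm operator of index zero. Testing (3.3) with primitives that vanish at $-3$ gives

$$
\rho w'(y)=f_2(y)+\int_y^0(f_0-ikf_1-k^2\rho w)\,dy'+\lambda\int_{(y,0]}w\,d\mu. \tag{3.4}
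$$

We also use the form $\mathcal B(w,v)=\int_{-\infty}^0\rho w'v'dy-\lambda\int wv\,d\mu$ on the half-line.

**Lemma 3.1.** *(a) The minimum in (2.3) is attained and positive. The kernel of $B_{\lambda_*,0}$ is spanned by a non-decreasing Lipschitz function $\varphi$, which is a negative constant for $y\le-1$.*

*(b) Let $0<\lambda\le\lambda_*$ and $s>0$. The kernel of $B_{\lambda,s}$ is trivial if $s\ne\lambda$, and is spanned by $\psi$ if $s=\lambda$.*

*Proof.* (a) The constraint set is non-empty because $\mu$ is not a point mass. A minimizer exists by compactness. It is non-constant and lies in the kernel. Replacing it by a primitive of $|v'|$ with $\mu$-mean zero does not decrease $\int v^2d\mu=\frac12\iint(v(y)-v(y'))^2d\mu\,d\mu$. So there is a non-decreasing minimizer. By (3.4) it is Lipschitz and constant for $y\le-1$. The constant is negative because the mean is zero. By (3.4) and Gronwall's inequality, an element of the kernel which vanishes at $y=0$ vanishes identically. Hence the kernel is one-dimensional.

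(b) Extend an element $w$ of the kernel by $w(-3)e^{s(y+3)}$. This identifies the kernel with the solutions in $H^1(-\infty,0)$ of $\mathcal B(w,v)=-s^2\int\rho wv$. For every $\lambda>0$,

$$
\mathcal B(\psi,v)=\lambda\int\rho\psi v'-\lambda\int\rho(\psi v)'=-\lambda^2\int\rho\psi v. \tag{3.5}
$$

A second independent solution, for any $s>0$, would give a plane on which $\mathcal B$ is negative definite. But $\mathcal B(v,v)\ge0$ on the hyperplane $\int v\,d\mu=0$, by (2.3). ∎

For $k\ne0,\pm\lambda$ define $T(k)f=J_kw$, where $w$ solves (3.3). We separate the two modes of Lemma 3.1 from $T$. Put

$$
e_0=J_0\varphi,\qquad e=J_\lambda\psi,\qquad \Lambda f=\varphi_\infty^{-2}\langle f,e_0\rangle.
$$

The cubic part of $\mathcal L$ at $e_0$ is $-\frac12\rho\varphi'^3$, so (2.4) gives

$$
\Lambda N_2(e_0,e_0)=1. \tag{3.6}
$$

Fix a real even function $\theta\in C_c^\infty(-\lambda_*/2,\lambda_*/2)$ equal to $1$ near $0$. Define the remainder $R$ by $T=S+T_{\rm res}+R$, where

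$$
S(k)f=\frac{\Lambda f}{\varepsilon+|k|}\,e_0,\qquad
T_{\rm res}(k)f=\frac{\theta(k-\lambda)}{2\lambda(k-\lambda)}\langle f,\bar e\rangle e-\frac{\theta(k+\lambda)}{2\lambda(k+\lambda)}\langle f,e\rangle\bar e.
$$

We write $S$ and $R$ also for the corresponding Fourier multipliers. For a weight $m>0$ and a continuous function $f:\mathbb R\to E$, set

$$
|f|_m=\sup_x\frac{|f(x)|}{m(x)},\qquad \|f\|_m=|f|_m+\sup_{x,\ 0<|t|\le1}\frac{|f(x+t)-f(x)|}{|t|^{1/2}m(x)},
$$

and let $X_m$ be the space with norm $\|\cdot\|_m$. The same notation applies to scalar functions.

**Lemma 3.2** (Fourier multiplier estimate). *Let $m$ be a finite sum of positive multiples of functions $(1+(x-x_0)^2/L^2)^{-1}$ with $L\ge1/\varepsilon$. Then*

$$
\|Sf\|_m\le C\varepsilon^{-1}|f|_m,\qquad \|\partial_xSf\|_m+\|Rf\|_m\le C\log(1/\varepsilon)\,\|f\|_m.
$$

*The operators $S$ and $R$ depend continuously on $\varepsilon>0$ in operator norm.*

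The proof is in the Appendix.

It remains to interpret the singular multiplier $T_{\rm res}$. Call a real $E$-valued function *symmetric* if its components are even, odd and even in $x$, respectively. The maps $N$, $S$ and $R$ preserve this property. For $f=O(x^{-4})$ put

$$
\Theta f=\theta(D-\lambda)\langle f,\bar e\rangle,\qquad z[f](x)=-\frac i\lambda\int_x^\infty e^{i\lambda(x-x')}\Theta f(x')\,dx'.
$$

Then $z=z[f]$ solves

$$
z'=i\lambda z+\frac i\lambda\Theta f. \tag{3.7}
$$

Fix a smooth non-decreasing function $H$ with $H(x)+H(-x)=1$ and $H=1$ on $[1,\infty)$. For a function $u$ on $[-1,\infty)$ write $u^\sharp(x)=H(x)u(x)+H(-x)\overline{u(-x)}$. For symmetric $f$ define

$$
Ff=\operatorname{Re}\big(z[f]^\sharp e\big),\qquad G=S+R+F,\qquad a[f]=\operatorname{Im}z[f](0).
$$

The function $Ff$ is symmetric. Since $\overline{\Theta f(-x)}=\Theta f(x)$, the function $\overline{z(-x)}$ also solves (3.7). It therefore equals $z(x)-2ia[f]e^{i\lambda x}$, and so

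$$
z[f]=z[f]^\sharp+2i\,a[f]\,H(-x)e^{i\lambda x}. \tag{3.8}
$$

Suppose that $a[f]=0$. Then $z[f]^\sharp$ is an integrable solution of (3.7), so $\widehat{Gf}=T\hat f$ almost everywhere. Consequently:

> If $a[f]=0$, then $Gf=Jw$ for a solution $w$ of (3.2) which is even in $x$.

Our task is thus to solve

$$
\xi=GN(\xi),\qquad a[N(\xi)]=0. \tag{3.9}
$$

By (3.6), keeping only $S$ and $N_2$ in the first equation gives the equation of Remark 2.1.

## 4. Linearization at Benjamin–Ono solitons

We treat two configurations together.

- *One hump:* $q=q_0$ and, by convention, $\ell=1/\varepsilon$.
- *Two humps:* $q=q_0(\cdot-\ell)+q_0(\cdot+\ell)$, with $\varepsilon\ell$ large.

Solutions will be measured with the weight $p$, and right-hand sides with the weight $n$, where

$$
p=(1+x^2/\ell^2)^{-1},\qquad n=p\,(q+p/\ell).
$$

Directly from the definitions,

$$
\int q\le4\pi,\qquad q+n\le C\varepsilon p,\qquad n\le C\varepsilon\ell q,\qquad \int_x^\infty n\le Cp(x)\quad(x\ge-1). \tag{4.1}
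$$

Convolution with a fixed Schwartz function preserves each of these weights, uniformly in $\varepsilon$ and $\ell$. The symbol $\theta(k-\lambda)$ has compact support and vanishes near $k=0$. Hence (3.7), (4.1) and Lemma 3.2 give, for every $j\ge0$,

$$
\|\partial_x^jFf\|_p+|a[f]|\le C_j|\Theta f|_n,\qquad |\Theta f|_n\le C_j|\partial_x^jf|_n, \tag{4.2}
$$

$$
\|Sf\|_p+\|Gf\|_p\le C\|f\|_n,\qquad \|\partial_xSf\|_p+\|Rf\|_p\le C\nu\|f\|_n. \tag{4.3}
$$

The leading part of $DN(qe_0)$ is the operator $Vv=2qN_2(e_0,v)$. It satisfies

$$
\|Vv\|_n\le C\|v\|_p,\qquad |\Theta VSf|_n\le C\nu\|f\|_n. \tag{4.4}
$$

The second bound follows from (4.2) with $j=1$, from (4.3), and from $|q'|\le C\varepsilon q$.

For two humps we need a Lagrange multiplier $b$ to hold the humps in place. Fix an odd function $\kappa\in C_c^\infty(\mathbb R)$ with $\int\kappa Q'=1$, and put

$$
\kappa_\ell(x)=\kappa(\varepsilon(x-\ell))-\kappa(\varepsilon(x+\ell)),\qquad e_1=(\varphi_\infty1_{(-2,-1)},0,0),\qquad \tau=\varepsilon\kappa_\ell\,e_1.
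$$

Then $\Lambda e_1=1$, the function $\tau$ is symmetric, $\|\tau\|_n\le C$, and $|\Theta\tau|_n\le C\varepsilon$. Finally let $\sigma(v)=\Lambda N_2(e_0,v)$, so that $\sigma(e_0)=1$. For one hump, the multiplier $b$ and the constraint in (4.5) are omitted.

**Lemma 4.1.** *For every symmetric $h\in X_p$ there is a unique pair $(v,b)$, with $v\in X_p$ symmetric and $b\in\mathbb R$, such that*

$$
v=G(Vv+b\tau)+h,\qquad \int\kappa_\ell\,\sigma(v)\,dx=0. \tag{4.5}
$$

*It satisfies $\|v\|_p+|b|\le C\|h\|_p$.*

*Proof. Step 1: the long wave.* We first prove the assertion with $S$ in place of $G$. Use the variable $X=\varepsilon x$, and let $K=(1+|D_X|)^{-1}$. By the argument in the Appendix with $\varepsilon=1$, we have $\|Kf\|_Q\le C|f|_Q$. So $s\mapsto K(Qs)$ is compact on the space $C_b(\mathbb R)$ of bounded continuous functions, and every bounded solution of $s=2K(Qs)$ lies in $H^1$.

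We use the nondegeneracy of the Benjamin–Ono soliton [5, 16]: *the kernel of $|D|+1-2Q$ in $H^1(\mathbb R)$ is spanned by $Q'$.* It follows that $I-2KQ$ is invertible on even functions in $C_b$. Moreover its range annihilates $QQ'$, whereas $\int QQ'\,K\kappa=\frac12$. Hence

$$
(s,b)\mapsto\Big(s-K(2Qs+b\kappa),\ \int\kappa s\Big) \tag{4.6}
$$

is injective, and so is an isomorphism of $C_b\times\mathbb R$.

Put $s=\sigma(v)$ and $h_0=\sigma(h)$, so that $v=h+(s-h_0)e_0$. For one hump the problem is $s=2K(Qs)+h_0$, which has just been solved. For two humps, write $Q_\pm=Q(\cdot\mp\varepsilon\ell)$ and $\kappa_\pm=\kappa(\cdot\mp\varepsilon\ell)$. Since $s$ is even, the problem is

$$
s=h_0+t_++t_-,\qquad t_\pm=K(2Q_\pm s\pm b\kappa_\pm),\qquad \int\kappa_+s=0.
$$

With $M=\|s\|_\infty+|b|$ we have $|t_\pm|\le CMQ_\pm$, and

$$
t_+-K(2Q_+t_++b\kappa_+)=2K\big(Q_+(h_0+t_-)\big),\qquad \int\kappa_+t_+=-\int\kappa_+(h_0+t_-).
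$$

Invert (4.6) and use $t_-(X)=t_+(-X)$. This gives $M\le C\|h_0\|_\infty+C(\varepsilon\ell)^{-2}M$, and hence $M\le C\|h_0\|_\infty$. The Fredholm alternative gives existence. In both configurations, Lemma 3.2 and $q\le C\varepsilon p$ then give $\|v-h\|_p\le C\|h_0\|_\infty$.

*Step 2: the short wave.* We claim that $I-FV$ has a uniformly bounded inverse on symmetric functions in $X_p$. Let $\omega(x)=\exp(M\int_{|x|}^\infty q)$, where now $M$ is a large constant. Then $1\le\omega\le e^{2\pi M}$ and $|\omega'|\le4M\varepsilon\omega$. If $\varepsilon$ is small in terms of $M$, it follows that $\omega(x-t)\le2(1+|t|)\omega(x)$ for all $x$ and $t$.

Thus $|v|\le p\omega$ implies $|\Theta Vv|\le Cqp\omega$, with $C$ independent of $M$. For $x\ge-1$ we obtain

$$
|z[Vv](x)|\le C\int_x^\infty qp\omega\le C(M^{-1}+\varepsilon)\,p(x)\omega(x).
$$

Fix $M$ so that $FV$ has norm at most $\frac12$ with respect to $|\cdot|_{p\omega}$. The claim follows from the Neumann series and the bound $\|FVv\|_p\le C|v|_p$.

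*Step 3: the coupling.* With $f=Vv+b\tau$,

$$
v-Gf=(I-FV)(v-Sf)-Rf-FVSf-bF\tau.
$$

By Steps 1 and 2, the first term on the right defines an isomorphism from the constrained pairs $(v,b)$ onto the symmetric functions in $X_p$, with uniformly bounded inverse. By (4.2)–(4.4), the other terms have norm at most $C\nu(\|v\|_p+|b|)$. ∎

## 5. Existence and shape near the long-wave limit

The proof of Theorem 2.2 has three ingredients:

1. solutions of the first equation in (3.9), up to the multiplier $b$;
2. a formula for the phase of the ripple between two humps, which shows when $a=0$;
3. a flow force identity, which determines the sign of $b$.

### 5.1. Correcting an approximate solution

**Lemma 5.1.** *There is $\delta_0>0$ with the following property. Let $\xi_*$ be symmetric, put $h=GN(\xi_*)-\xi_*$, and suppose that*

$$
\|\xi_*-qe_0\|_q\le\delta_0,\qquad \ell\,\|h\|_p\le\delta_0.
$$

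*Then the equation $\xi=G(N(\xi)+b\tau)$ has a symmetric solution $\xi=\xi_*+v$ with $\|v\|_p+|b|\le C\|h\|_p$. All derivatives $\partial_x^j\xi$ belong to $X_p$. If $\xi_*$ depends continuously on $(\varepsilon,\ell)$, then so do $\xi$ and $b$.*

*Proof.* Let $\mathcal M(v)=N(\xi_*+v)-N(\xi_*)-Vv$. Since $pq\le n$ and $p^2\le\ell n$, on a ball of radius $r\le1/\ell$ in $X_p$ we have

$$
\|\mathcal M(v)-\mathcal M(\tilde v)\|_n\le C\big(\|\xi_*-qe_0\|_q+\varepsilon+\ell r\big)\|v-\tilde v\|_p. \tag{5.1}
$$

We must solve (4.5) with $h+G\mathcal M(v)$ in place of $h$. By Lemma 4.1 this is a contraction problem on a ball of radius $C\|h\|_p$.

As $(\varepsilon,\ell)$ varies, the spaces $X_p$ and $X_n$ keep locally equivalent norms. The operators $G:X_n\to X_p$ and $V$, the function $\tau$ and the constraint functional all vary continuously in norm. For $F$ this uses $\int_x^\infty(x'-x)n(x')dx'=O(x^{-2})$. So the fixed point is continuous in the parameters.

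For smoothness, suppose that the derivatives of $\xi$ up to order $j$ lie in $X_p$. Differentiate the equation $j$ times and take a difference quotient. The $F$-term is bounded by (4.2), and the $S$-term is bounded because $\partial_xS$ is. In the $R$-term, the difference quotient of $\partial_x^j\xi$ is acted on by an operator of norm $O(\nu)$, and can be absorbed. Hence these quotients are bounded in $X_p$, which gives $\partial_x^{j+1}\xi\in X_p$. ∎

### 5.2. One hump

**Lemma 5.2.** *For small $\varepsilon$ there is a symmetric solution of $U=GN(U)$, continuous in $\varepsilon$, with $\|U-q_0e_0\|_{q_0}\le C\nu$. The real number*

$$
A(\varepsilon)=a[N(U)]
$$

*is continuous in $\varepsilon$, and $A=O(\varepsilon^j)$ for every $j$.*

*Proof.* Here $q_0=2\varepsilon p$ and $n=3\varepsilon p^2$. Take $\xi_*=q_0e_0$. By (3.6) and the Benjamin–Ono equation, $SN_2(\xi_*,\xi_*)=\xi_*$. So (4.2) with $j=1$ and (4.3) give $\|h\|_p\le C\varepsilon\nu$, and Lemma 5.1 provides $U$.

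To estimate $A$, put

$$
\delta=|\Theta N(U)|_n,\qquad \Phi=FN(U),\qquad U_0=U-\Phi=(S+R)N(U).
$$

Comparison with $N(q_0e_0)$ gives $\delta\le C\varepsilon\nu$, and (4.2) gives $\|\partial_x^j\Phi\|_p\le C_j\delta$. We claim that

$$
\|\partial_x^jU_0\|_p\le C_j(\varepsilon\nu^j+\nu\delta)\qquad(j\ge1). \tag{5.2}
$$

If this holds for orders below $j$, then $\|\partial_x^iU\|_p\le C_i(\varepsilon\nu^i+\delta)$ for $0\le i<j$. As $N$ vanishes to second order, the chain rule gives

$$
\|\partial_x^{j-1}N(U)\|_p\le C_j\varepsilon(\varepsilon\nu^{j-1}+\delta),\qquad
\|\partial_x^jN(U)\|_p\le C\varepsilon\|\partial_x^jU_0\|_p+C_j\varepsilon(\varepsilon\nu^j+\delta).
$$

Now (5.2) follows from Lemma 3.2, applied to $\partial_x^jU_0=(\partial_xS)\partial_x^{j-1}N(U)+R\,\partial_x^jN(U)$.

By (5.2), the chain rule and (4.2),

$$
|\Theta N(U_0)|_n\le C_j(\varepsilon\nu^j+\nu\delta).
$$

By (5.1), $N(U)=N(U_0)+V\Phi+\tilde f$ with $\|\tilde f\|_n\le C\nu\|\Phi\|_p$. Thus $(I-FV)\Phi=FN(U_0)+F\tilde f$, and Step 2 of Lemma 4.1 gives $\|\Phi\|_p\le C|\Theta N(U_0)|_n$. Therefore

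$$
\delta\le|\Theta N(U_0)|_n+C\|\Phi\|_p\le C_j(\varepsilon\nu^j+\nu\delta).
$$

For small $\varepsilon$ we conclude that $|A|\le C\delta\le C_j\varepsilon\nu^j$. ∎

If $A(\varepsilon)=0$, then $U$ solves (3.9). Otherwise we use two copies of $U$.

### 5.3. Two humps and the phase of the ripple

Fix $\Gamma>8$ and consider parameters with

$$
\Gamma^{-1}\le A(\varepsilon)^2\ell^3\le\Gamma. \tag{5.3}
$$

From here on, $o(\cdot)$ refers to $\varepsilon\to0$, uniformly under (5.3) for fixed $\Gamma$. Constants $C$ are independent of $\Gamma$, provided $\varepsilon$ is small in terms of $\Gamma$. By Lemma 5.2,

$$
\varepsilon^j\ell\to\infty\ \text{ for all }j,\qquad \ell A=o(1),\qquad \frac1{\varepsilon\ell^2}=o(A). \tag{5.4}
$$

Let $U_\pm=U(\cdot\mp\ell)$ and $\xi_*=U_++U_-$. Since $q_0(x-\ell)q_0(x+\ell)\le Cpq/(\varepsilon\ell^2)$,

$$
\|N(\xi_*)-N(U_+)-N(U_-)\|_n=o(A). \tag{5.5}
$$

Let $Z$ be the sum of the translates of $z[N(U)]^\sharp$ by $\pm\ell$. Then $Z(-x)=\overline{Z(x)}$. The map $f\mapsto z[f]$ commutes with translations, so (3.8) gives, for $x\ge-1$,

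$$
z[N(U_+)+N(U_-)]=Z+u_*,\qquad u_*(x)=2iA\,H(\ell-x)e^{i\lambda(x-\ell)}.
$$

Hence $G(N(U_+)+N(U_-))=\xi_*+\operatorname{Re}(u_*^\sharp e)$, and $\|GN(\xi_*)-\xi_*\|_p\le C|A|$.

Lemma 5.1 now gives a solution $\xi=\xi_*+v$ of $\xi=G(N(\xi)+b\tau)$, with $\|v\|_p+|b|\le C|A|$. Put

$$
f=N(\xi)+b\tau-N(U_+)-N(U_-),\qquad u=u_*+z[f].
$$

By (5.1), (5.4) and (5.5),

$$
\|f-Vv-b\tau\|_n=o(A),\qquad \|f\|_n\le C|A|. \tag{5.6}
$$

By construction, and because $Z(0)$ is real,

$$
v=(S+R)f+\operatorname{Re}(u^\sharp e),\qquad a[N(\xi)+b\tau]=\operatorname{Im}u(0). \tag{5.7}
$$

Since $n\le C\varepsilon\ell q$, Lemma 3.2 gives $\|(S+R)f\|_q\le C\ell|A|=o(1)$. Thus, uniformly in $x$,

$$
\xi=qe_0+\operatorname{Re}(u^\sharp e)+o(q),\qquad |u^\sharp|\le C|A|\,p. \tag{5.8}
$$

**Lemma 5.3.** *There is a continuous complex function $\alpha(\varepsilon,\ell)$, with $|\alpha|\le C$, such that*

$$
u(0)=2iA\,e^{\alpha-i\lambda\ell}.
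$$

*Proof.* Write $u(x)=2iA\,e^{i\lambda(x-\ell)}\beta(x)$. By (3.7), $\beta=H(\ell-x)+\beta_1$, where $\beta_1(+\infty)=0$ and

$$
|\beta_1'|=\frac{|\Theta f|}{2\lambda|A|}\le Cn\le C\varepsilon. \tag{5.9}
$$

By (5.6), (5.7), (4.3), (4.4) and $|\Theta\tau|_n\le C\varepsilon$,

$$
\big|\Theta f-\Theta V\operatorname{Re}(u^\sharp e)\big|_n=o(A).
$$

By (5.9), $\beta$ varies at rate $O(\varepsilon)$ outside $[\ell-1,\ell+1]$. So for $x\ge0$ and all $t\in\mathbb R$,

$$
|u^\sharp(t)|\le C|A|\Big(|\beta(x)|+\Big(\varepsilon+\frac1{1+(x-\ell)^2}\Big)\big(1+(x-t)^2\big)\Big).
$$

The kernel of $\theta(D-\lambda)$ is rapidly decreasing, and $\int n\le C$. It follows that, for $x\ge0$,

$$
|\beta_1'|\le Cq|\beta|+\eta,\qquad\text{where }\eta\ge0\text{ and }\int_0^\infty\eta=o(1). \tag{5.10}
$$

On $[\ell+1,\infty)$ we have $\beta=\beta_1$. Gronwall's inequality from $+\infty$ and $\int q\le4\pi$ give $\beta(\ell+1)=o(1)$. By (5.9), $\beta(\ell-1)=1+o(1)$.

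On $[0,\ell-1]$ we have $\beta'=\beta_1'$. Gronwall's inequality in both directions gives $C^{-1}\le|\beta|\le C$ there. We may therefore take

$$
\alpha=\log\beta(\ell-1)-\int_0^{\ell-1}\frac{\beta'}{\beta}\,dx,
$$

with the principal logarithm. This is continuous in $(\varepsilon,\ell)$, and bounded by (5.10). ∎

### 5.4. The flow force

**Lemma 5.4.** *Suppose that $r=u(0)$ is real. Then*

$$
2\varphi_\infty^2\,\varepsilon^2\,(1+o(1))\,b=\lambda^2r^2-2\pi\varphi_\infty^2\ell^{-3}+o(A^2).
$$

*Proof.* By (5.7) we have $a[N(\xi)+b\tau]=0$. So $\xi=Jw$, where $w$ is even in $x$ and solves (3.2) with right-hand side $N(\xi)+b\tau$. This right-hand side vanishes for $y<-2$. Therefore

$$
w(\cdot,-2-t)=P_t*w(\cdot,-2),\qquad P_t(x)=\frac{t}{\pi(t^2+x^2)}. \tag{5.11}
$$

Since all $\partial_x^j\xi$ lie in $X_p$, the function $w$ and its $x$-derivatives satisfy (2.5).

Define the flow force

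$$
\mathcal H(x)=\int_{-\infty}^0\big(w_x\mathcal L_{w_x}-\mathcal L\big)dy+\frac\lambda2\int w^2d\mu.
$$

Testing (3.2) with $w_x$ times a cutoff in $x$ gives $\mathcal H'=-b\langle\tau,\xi_x\rangle$. Also $\mathcal H(+\infty)=0$. We integrate by parts and use (5.8), $\langle e_1,e_0\rangle=\varphi_\infty^2$ and $\int\kappa Q'=1$, to obtain

$$
\mathcal H(0)=-b\int_0^\infty\langle\tau',\xi\rangle\,dx=\varphi_\infty^2\,\varepsilon^2\,(1+o(1))\,b. \tag{5.12}
$$

We now evaluate $\mathcal H(0)$ directly. Put $w_0=w(0,\cdot)$. Since $w_x(0,\cdot)=0$ and $q(0)=o(A)$, formula (5.8) gives

$$
w_0=r\psi+o(A)\ \text{ in }W^{1,\infty}(I),\qquad \mathcal H(0)=-\tfrac12\mathcal B(w_0,w_0)+O(|A|^3). \tag{5.13}
$$

It remains to find $w_0$ below the strip. By (5.8) and (5.9),

$$
w(x,-2)=r\psi(-2)\cos\lambda x+\varphi_\infty q(x)+\gamma(x),\qquad |\gamma|\le o(q)+C|A|\min(1,\varepsilon|x|).
$$

Note that $q_0=2\pi P_{1/\varepsilon}$. So (5.11) gives, with $s=t+1/\varepsilon$,

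$$
w_0(-2-t)=r\psi(-2-t)+\frac{4\varphi_\infty s}{\ell^2+s^2}+(P_t*\gamma)(0). \tag{5.14}
$$

We estimate the $t$-derivatives of these terms in $L^2(1,\infty)$.

For the last term use $|\partial_tP_t|\le P_t/t$. The part of $\gamma$ bounded by $o(q)$ contributes

$$
o(1)\,\Big\|\frac{s}{t(\ell^2+s^2)}\Big\|_{L^2(1,\infty)}=o(1)\big(\ell^{-3/2}+\varepsilon^{-1}\ell^{-2}\big)=o(A).
$$

The other part contributes $o(A)$ by dominated convergence, since $P_t*\min(1,\varepsilon|\cdot|)(0)$ is at most $1$ and tends to $0$ for each $t$.

The derivative of the middle term in (5.14) is $O(\ell^{-2})$ pointwise, so its inner product with $r\psi'$ is $o(A^2)$. Its squared norm is

$$
16\varphi_\infty^2\int_{1+1/\varepsilon}^\infty\frac{(\ell^2-s^2)^2}{(\ell^2+s^2)^4}\,ds=(2\pi+o(1))\,\varphi_\infty^2\ell^{-3},
$$

because $\int_0^\infty(1-s^2)^2(1+s^2)^{-4}ds=\pi/8$.

Finally $\mathcal B(\psi,\psi)=-\lambda^2$ by (3.5). Altogether,

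$$
\mathcal B(w_0,w_0)=-\lambda^2r^2+2\pi\varphi_\infty^2\ell^{-3}+o(A^2).
$$

With (5.12) and (5.13), this proves the lemma. ∎

The ripple and the deep flow thus contribute to the flow force with opposite signs, and can balance.

### 5.5. Proof of the main result

*Proof of Theorem 2.2.* Suppose that one of the solutions constructed above satisfies (3.9). Then $\xi=Jw$ for a non-zero critical point $w$ of (3.1), whose Lipschitz norm is $O(\varepsilon)$. Lemma 5.1 and the Poisson formula give the required regularity and the decay (2.5). By Section 3 we obtain a solitary wave.

If $A(\varepsilon)=0$ for all small $\varepsilon$, Lemma 5.2 therefore gives (a) and (b)(i).

Otherwise there are arbitrarily small $\varepsilon_0$ with $A(\varepsilon_0)\ne0$. Define $\ell_0$ by $A(\varepsilon_0)^2\ell_0^3=\Gamma/8$. Recall that $A$ is continuous and $A(0+)=0$. Let $\varepsilon_2\le\varepsilon_0$ be the smallest positive number at which $A^2\ell_0^3=\Gamma/8$. Let $\varepsilon_1$ be the largest number below $\varepsilon_2$ at which $A^2\ell_0^3=1/\Gamma$. Then (5.3) holds throughout the rectangle

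$$
[\varepsilon_1,\varepsilon_2]\times[\ell_0,2\ell_0].
$$

Hence $b$ and $\alpha$ are defined and continuous on it.

Let $j$ be an integer nearest to $3\lambda_*\ell_0/(2\pi)$, and put

$$
\vartheta(\varepsilon,\ell)=\lambda\ell-\operatorname{Im}\alpha-(j+\tfrac12)\pi.
$$

Since $\alpha$ is bounded, $\lambda=\lambda_*+O(\varepsilon)$ and $\ell_0$ is large, we have $\vartheta<0$ on the side $\ell=\ell_0$ and $\vartheta>0$ on the side $\ell=2\ell_0$.

Wherever $\vartheta=0$, Lemma 5.3 shows that $r=u(0)$ is real and that $C^{-1}A^2\le r^2\le CA^2$. On the side $\varepsilon=\varepsilon_1$ we have $A^2\ell^3\le8/\Gamma$, and on the side $\varepsilon=\varepsilon_2$ we have $A^2\ell^3\ge\Gamma/8$. As $C$ does not depend on $\Gamma$, we may first fix $\Gamma$ large and then take $\varepsilon_0$ small. Lemma 5.4 gives

$$
b<0\ \text{ on }\{\varepsilon=\varepsilon_1,\ \vartheta=0\},\qquad b>0\ \text{ on }\{\varepsilon=\varepsilon_2,\ \vartheta=0\}.
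$$

By compactness, for large $M$ the function

$$
\tilde b=b+M\Big(\varepsilon-\frac{\varepsilon_1+\varepsilon_2}2\Big)|\vartheta|
$$

is negative on the whole side $\varepsilon=\varepsilon_1$ and positive on the whole side $\varepsilon=\varepsilon_2$.

The Poincaré–Miranda theorem [17] states that two continuous functions on a rectangle have a common zero if the first has opposite signs on one pair of opposite sides and the second on the other pair. Applied to $(\tilde b,\vartheta)$, it gives a point at which $\vartheta=0$ and $b=0$. By (5.7), the corresponding $\xi$ solves (3.9).

Since $\varepsilon_0$ was arbitrarily small, this proves (a). Statement (b)(ii) follows from (5.3), (5.4) and (5.8). For bounded $x$, (5.8) and (5.9) give $\zeta=r\psi(y)\cos\lambda x+o(A)$. Lemma 5.4 with $b=0$ gives $\lambda^2r^2\ell^3\to2\pi\varphi_\infty^2$, which proves (c). ∎

## Appendix. Proof of the Fourier multiplier estimate

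### A.1. Bounds for the symbol

We show that $R(k)$ extends to a continuous $\mathcal L(E)$-valued function on $\mathbb R$, smooth for $k\ne0$, with

$$
\|\partial_k^jR(k)\|\le C(\varepsilon+|k|)^{-j}\qquad(k\ne0,\ j=0,1,2). \tag{A.1}
$$

The form $B_{\lambda,s}$ is entire in $(\lambda,s)$. Formula (3.4) converts expansions of its inverse in $H^1(I)$ into expansions of $T$ in $\mathcal L(E)$. By Lemma 3.1 and the symmetry $R(-k)=\overline{R(k)}$, only three regions need attention.

**Near $k=0$.** The kernel of $B_{\lambda_*,0}$ is spanned by $\varphi$. By (2.4), both $\partial_sB(\varphi,\varphi)$ and $\partial_\varepsilon B(\varphi,\varphi)$ equal $\varphi_\infty^2$ there. Lyapunov–Schmidt reduction therefore gives, for $\pm k\ge0$,

$$
T(k)=\frac{T_\pm(\varepsilon,k)}{d(\varepsilon,|k|)},\qquad T_\pm(0,0)f=\langle f,e_0\rangle e_0,\qquad d(\varepsilon,s)=\varphi_\infty^2(\varepsilon+s)+O(\varepsilon^2+s^2).
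$$

Here $T_\pm$ and $d$ are analytic, and $T_+=T_-$ at $k=0$. On each side of $k=0$, the difference $T-S$ is thus an analytic function vanishing to second order at $(\varepsilon,k)=(0,0)$, divided by $(\varepsilon+|k|)\,d$. This gives (A.1).

**Near $k=\lambda$.** The kernel of $B_{\lambda,\lambda}$ is spanned by $\psi$, and at $s=\lambda$

$$
\partial_sB(\psi,\psi)=2\lambda\int_I\rho\psi^2+\psi(-3)^2=2\lambda.
$$

So $T$ has a simple pole with residue $f\mapsto\langle f,\bar e\rangle e/(2\lambda)$. The term $T_{\rm res}$ removes it, and the difference is analytic in $(\lambda,k)$ near $(\lambda_*,\lambda_*)$.

**Large $k$.** Consider (3.3) with $k$ in place of $|k|$, for complex $k$ with $\operatorname{Re}k$ large and $|\operatorname{Im}k|\le\frac14\operatorname{Re}k$. We also allow complex $\lambda$ near $\lambda_*$. Fix $y_0\in I$ and put

$$
\omega=e^{-|k||y-y_0|/2},\qquad \mathcal E=\int_I\omega\,(|w'|^2+|k|^2|w|^2)\,dy.
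$$

The fundamental theorem of calculus gives $\sup\omega|w|^2\le C\mathcal E/|k|$. Test (3.3) with $\omega\bar w$ and take real parts. The boundary term is non-negative and the $\mu$-term is $O(\mathcal E/|k|)$. Hence

$$
\mathcal E\le C|f|\,|k|^{-1/2}\mathcal E^{1/2}.
$$

In particular the problem is uniquely solvable, and $|k||w(y_0)|\le C|f|$. Also, the mean of $|w'|$ over an interval of length $1/|k|$ containing $y_0$ is at most $C|f|$. By (3.4), the oscillation of $\rho w'-f_2$ on such an interval is at most $C|f|$. So $T(k)$ is uniformly bounded on $E$ in the sector, and Cauchy's estimates give (A.1).

In each region the argument also shows that $R$ is continuous in $\varepsilon>0$ with respect to the seminorms in (A.1).

### A.2. Bounds for the operators

Decompose $R=\sum R_\Omega$ by a smooth dyadic partition of unity, with $\Omega=\varepsilon,2\varepsilon,4\varepsilon,\dots$ The first piece is supported in $|k|\le2\varepsilon$, and the others in $\Omega/2\le|k|\le2\Omega$. By (A.1) and two integrations by parts, the kernels of $R_\Omega$ and $\Omega^{-1}\partial_xR_\Omega$ are bounded by $CP_{1/\Omega}$. For the first piece this uses that the jump of $\partial_kR$ at $k=0$ is $O(1/\varepsilon)$.

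Since $P_{1/\Omega}*P_L=P_{L+1/\Omega}\le2P_L$ for $L\ge1/\varepsilon$, we have $P_{1/\Omega}*m\le2m$. Each of the $O(\log(1/\varepsilon))$ pieces with $\Omega\le1$ is therefore bounded on $X_m$, uniformly.

For $\Omega>1$ the kernels have mean zero. Replacing $f(x-t)$ by $f(x-t)-f(x)$ in the convolution gives

$$
|R_\Omega f|_m\le C\Omega^{-1/2}\|f\|_m,\qquad |\partial_xR_\Omega f|_m\le C\Omega^{1/2}\|f\|_m.
$$

These pieces sum to a bounded operator on $X_m$, because $\sum_\Omega\min(\Omega^{-1/2},|t|\Omega^{1/2})\le C|t|^{1/2}$. This proves the estimate for $R$. The symbol $ikS(k)$ also satisfies (A.1), which gives the estimate for $\partial_xS$.

For $S$ itself the same kernel bounds give $|S_\Omega f|_m\le C\Omega^{-1}|f|_m$ and $|\partial_xS_\Omega f|_m\le C|f|_m$. Hence $\|S_\Omega f\|_m\le C(\Omega^{-1}+\Omega^{-1/2})|f|_m$, and summation gives $\|Sf\|_m\le C\varepsilon^{-1}|f|_m$.

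Applying these estimates to differences of symbols proves continuity in $\varepsilon$. This completes the proof of Lemma 3.2. ∎
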